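\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\wt}{\widetilde{\mathfrak t}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cI}{\mathcal I}
\newcommand{\hX}{\widehat X}
\newcommand{\hV}{\widehat V}
\newcommand{\hC}{\widehat C}
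\newcommand{\hI}{\widehat I}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\oS}{\overline\Sigma}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\PV}{PV}

\title{Igusa varieties and Shalika germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Langlands proposed to compute the Shalika germs of a $p$-adic reductive group as principal value integrals on a normal crossings model of a degenerating family of orbits. Explicit models have been available in small rank, and over the regular and subregular classes. We construct an explicit orbifold model for every group and every maximal torus, with one boundary divisor for each nilpotent orbit, and obtain a principal value formula for every germ. The models are pulled back from a Weyl group equivariant semistable reduction of the adjoint quotient.
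\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Degenerating orbits in harmonic analysis}\label{Sec:intro-germs}
Let $G$ be a connected reductive group over a field $F$ of characteristic zero, with a maximal torus $T$ and Weyl group $W$. Write $\ft\subset\fg$ for the Lie algebras, and $\chi=(\chi_1,\dots,\chi_r):\fg\to\fc=\ft/W$ for the adjoint quotient, given by homogeneous invariant polynomials. We call
\[
X=X_G:=\fg\times_\fc\ft\ \xrightarrow{\ u\ }\ \ft
\]
the \emph{adjoint family}. Its fiber over a regular element $\gamma$ is the orbit of $\gamma$, and its fiber over $0$ is the nilpotent cone. The fibers of $X_0:=u^{-1}(\ft^\reg)$ carry the volume form $\omega=dY/(d\chi_1\wedge\dots\wedge d\chi_r)$, where $dY$ is a constant volume form on $\fg$.

Suppose that $F$ is a finite extension of $\mathbb Q_p$. The center plays no role in what follows (Remark~\ref{Rem:center}), so suppose also that $\fg$ is semisimple. For $\gamma\in\fg(F)$ regular semisimple and $f\in C_c^\infty(\fg(F))$, put
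\[
\Phi(\gamma,f)=\int_{\Ad G(F)\gamma}f\,|\omega| .
\]
On each Cartan subalgebra this is a constant multiple of the usual normalized orbital integral. Let $e$ run through representatives of the nilpotent $G(F)$-orbits. Fix an invariant volume form $\eta_e$ on the orbit of $e$, and let $\mu_e(f)$ be the integral of $f\,|\eta_e|$ over $\Ad G(F)e$, which converges by \cite{Rao}. Let $b(e)$ be the codimension of the orbit in the nilpotent cone. By Shalika and Harish-Chandra (\cite{Shalika}, \cite[\S8]{HC}, \cite[\S17]{Kottwitz}) there are unique numbers $\Gamma_e(\gamma)$, the \emph{Shalika germs}, such that for every $f$
\begin{equation}\label{Eq:Shalika}
\Phi(\tau^2\gamma,f)=\sum_e|\tau|^{b(e)}\,\Gamma_e(\gamma)\,\mu_e(f)
\qquad\text{for all small }\tau\in F^\times .
\end{equation}

This characterizes the germs without computing them. The germ at $e=0$ was found by Rogawski \cite{Rogawski}. For tamely ramified elements of $\mathfrak{gl}_n$ there are combinatorial formulas \cite{Waldspurger,KT}, and in large residue characteristic there is an inductive procedure due to Tsai \cite{Tsai}. No elementary formula can be expected in general, since some germs count points on hyperelliptic curves \cite{Hales-hyp}.

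\subsection{The construction of Langlands}
In \cite{Langlands}, Langlands proposed to find geometric formulas for the germs by means of Igusa's theory of asymptotic expansions \cite{Igusa}. One restricts the family of orbits to a curve through the origin with regular tangent direction, and completes it to a smooth space, proper over the product of $\fg$ with the curve, whose special fiber has normal crossings. Such a space is called an \emph{Igusa variety}. The terms of the expansion are then principal value integrals \cite{LS-PV} on the special fiber. Hironaka's theorem shows that Igusa varieties exist, but gives no information about their divisors. The problem is to construct one for which the divisors and the integrands are known.

Grothendieck's simultaneous resolution of $X$ depends on a Borel subgroup containing $T$. It is not $W$-equivariant, and so it is not defined over $F$ for a general torus. Langlands used all the Borel subgroups containing a torus at once, and was led to his \emph{variety of stars}, which is singular in general. The program was carried out for forms of $SL(3)$ by Langlands and Shelstad \cite{Langlands,LS-SL3}, and for $GSp(4)$ by Hales \cite{Hales-GSp4}. For general groups it has produced the regular germs \cite{Shelstad} and the subregular germs \cite{Hales-sub}. To our knowledge, no construction has been given that covers all groups and all nilpotent orbits. We give one here.

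\subsection{Results: semistability and Igusa varieties}
We treat all curves at once, by modifying the whole adjoint family. Over $\overline F$, the intersections of root hyperplanes in $\ft$ are the centers $\fz_M$ of the Lie algebras $\fm$ of the Levi subgroups $M\supset T$. Blowing up those with $M\neq T$ in order of increasing dimension gives the wonderful model $\wt\to\ft$ of \cite{DP}. Its boundary $\sum D_M$ has simple normal crossings. The variety $X$ has a stratum $X_{M,O}$ for each $M$ and each nilpotent $M$-orbit $O\subset\fm$ (Definition~\ref{Def:strata}). Let $b(M,O)$ be the codimension of $O$ in the nilpotent cone of $\fm$.

In Definition~\ref{Def:Y} we introduce a stack $\cY$ over $F$, with an action of $G\times W$ and an equivariant morphism $\cY\to X$.

\begin{theorem}[Semistability theorem]\label{Th:semistable}
The stack $\cY$ is a smooth Deligne--Mumford stack. The morphism $\cY\to X$ is proper and is an isomorphism over $X_0$, and $u$ lifts to a morphism $\tilde u:\cY\to\wt$. Over $\overline F$ the following hold.
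\begin{enumerate}
\item The complement of $X_0$ is a simple normal crossings divisor. Its irreducible components $E_{M,O}$ are indexed by the pairs with $M\neq T$. A set of components has a common point if and only if the corresponding strata form a chain in the closure order.
\item We have $\tilde u^*D_M=2\sum_OE_{M,O}$. \'Etale locally there are coordinates $(s_j,w_l,x_m)$ on $\cY$ and $(t_i,w_l)$ on $\wt$, with the $s_j$ and the $t_i$ defining the boundaries, in which $\tilde u$ is given by $t_i=\prod_{j\in J_i}s_j^2$ for pairwise disjoint sets $J_i$.
\item As a section of the relative logarithmic canonical bundle of $\tilde u$, the form $\omega$ has divisor $\sum b(M,O)\,E_{M,O}$.
\end{enumerate}
\end{theorem}

Thus $\tilde u$ becomes semistable once we take square roots of the divisors $D_M$. The general theorems on semistable reduction \cite{AK,ALT} allow an unspecified alteration of the base and an unspecified modification of the total space.

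Now let $\fg$ be semisimple and $\gamma\in\ft^\reg(F)$. Complete a nilpotent element $e\in\fg(F)$ to an $\mathfrak{sl}_2$-triple $(e,h,e_-)$ over $F$, and let $S=e+\ker\ad e_-$ be the Slodowy slice. Since $\fg=[\fg,e]\oplus\ker\ad e_-$, the equation $dY=\eta_e\wedge dy$ at $e$ defines a constant volume form $dy$ on $S$. Put
\[
\Sigma=\Sigma_{e,\gamma}:=S\cap\chi^{-1}(\chi(\gamma)),
\qquad
\omega_e:=dy/(d\chi_1\wedge\dots\wedge d\chi_r).
\]
This is a smooth affine variety of dimension $b(e)$ with a volume form.

\begin{theorem}[Igusa varieties]\label{Th:Igusa}
There is a smooth Deligne--Mumford stack $\cI_\gamma$ over $F$, with a proper $G$-equivariant morphism $(\pi,\tau):\cI_\gamma\to\fg\times\bA^1$, having the following properties.
\begin{enumerate}
\item Over $\tau\neq0$ it is an isomorphism onto $\{(Y,\tau):\chi(Y)=\chi(\tau^2\gamma)\}$.
\item Over $\overline F$ the fiber $\tau=0$ is a reduced simple normal crossings divisor $\sum E_O$, with one smooth divisor $E_O$ for each nilpotent orbit $O\subset\fg$. The form $\omega\wedge d\tau$ vanishes to order $b(G,O)$ along $E_O$.
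\item For $e\in O(F)$, the fiber $\oS$ of $E_O\to\fg$ over $e$ is smooth and proper, and contains $\Sigma$ as a dense open substack. The complement is the simple normal crossings divisor cut out by the $E_{O'}$ with $O\subset\overline{O'}$ and $O'\neq O$. The form $\omega_e$ has a pole of order $1+\dim O'-\dim O$ along $E_{O'}$.
\end{enumerate}
\end{theorem}

Curved arcs, and curves in the group as considered by Langlands, are treated in Section~\ref{Sec:curves}.

\subsection{Principal values}
Let $F$ again be $p$-adic. For $(Y,v)\in X_0(F)$, let $\inv(Y,v)\in H^1(F,T)$ be the class of the torsor $\{g:\Ad(g)v=Y\}$. It distinguishes the finitely many $G(F)$-orbits in the stable class of $v$. For a function $\kappa:H^1(F,T)\to\mathbb C$ put
\[
\Gamma^\kappa_e(\gamma)=\sum_{\gamma'}\kappa(\inv(\gamma',\gamma))\,\Gamma_e(\gamma'),
\]
where $\gamma'$ represents the $G(F)$-orbits in the stable class of $\gamma$. The indicator function of the trivial class gives $\Gamma_e(\gamma)$, and characters give the $\kappa$-germs of endoscopy.

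\begin{theorem}[Germ formula]\label{Th:germ}
The function $y\mapsto\inv(y,\gamma)$ on $\Sigma(F)$ extends to a locally constant function on $\oS(F)$, and
\[
\Gamma_e^\kappa(\gamma)=\PV\!\int_{\oS(F)}\kappa(\inv(y,\gamma))\,|\omega_e| .
\]
\end{theorem}

The principal value exists because none of the poles in Theorem~\ref{Th:Igusa}(3) is simple. There is no restriction on the residue characteristic, on the ramification of $T$, or on $e$.

\subsection{Weighted strata}
The stack $\cY$ is obtained by one weighted blowup for each stratum of $X$, starting with the deepest. The weights are those of the contracting action on a Slodowy slice. The main point is that the resulting filtration does not depend on the slice (Proposition~\ref{Prop:invariance}). After a stratum is blown up, a neighborhood of the exceptional divisor is smoothly equivalent to the product of a line with a part of the original space where that stratum is absent. Everything done on that part can then be pulled back, and this drives an induction.

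For cones with all weights equal to one, this pattern is due to MacPherson and Procesi \cite{MP}. Stack-theoretic weighted blowups are developed in \cite{ATW,QR}, and we use W{\l}odarczyk's presentation of them as torus quotients \cite{Wlodarczyk}. Knutson \cite{Knutson} has constructed orbifold resolutions of Richardson varieties whose boundary strata are likewise indexed by chains. Restricting orbital integrals to a slice, as we do in Section~\ref{Sec:germ-proof}, is a technique of Harish-Chandra \cite{HC}. That step is elementary; the new content lies in Theorems~\ref{Th:semistable} and~\ref{Th:Igusa}.

\subsection{Orbifolds and varieties}
Our spaces differ from those of Langlands in two ways. We do not use stars, and we do not claim to resolve the variety of stars. We also allow finite abelian stabilizers on the boundary, which is what lets us avoid auxiliary divisors. The stabilizers do not complicate the analysis: each of our stacks is the quotient of a smooth variety by a split torus, and all integrals are taken on that variety.

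\section{Definitions of the spaces}

Schemes are separated and of finite type over a field of characteristic zero. A function $\phi$ on a $\Gm$-scheme has \emph{weight} $n$ if $\phi(s\cdot x)=s^n\phi(x)$.

\subsection{Weighted blowups}

\begin{definition}
A \emph{weighting} of a scheme $U$ along a closed subset $Z$ is a decreasing sequence of ideals $I_n\subset\cO_U$, $n\in\bZ$, such that $I_n=\cO_U$ for $n\le0$, the zero set of $I_n$ is $Z$ for $n>0$, $I_mI_n\subset I_{m+n}$, and $\bigoplus_{n\ge0}I_n$ is locally a finitely generated algebra. We write
\[
B(U,I)\subset\Spec_U\bigoplus_{n\in\bZ}I_n\,s^{-n}
\]
for the complement of the common zeros of the $I_ns^{-n}$ with $n>0$.
\end{definition}

The group $\Gm$ acts on $B(U,I)$ over $U$, with $s$ of weight one. The locus $s\neq0$ is $(U\smallsetminus Z)\times\Gm$. The quotient $[B(U,I)/\Gm]$ is the stack-theoretic Proj of $\bigoplus_{n\geq0}I_n$, so it is a Deligne--Mumford stack, proper over $U$; see \cite{ATW,QR,Wlodarczyk}. The construction commutes with flat base change. We allow $Z$ to be empty.

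\subsection{Weighted stratifications}
Fix an integer $N$ and put $\bT=\Gm^N$.

\begin{definition}
A \emph{weighted stratification} of a scheme $V$ is a chain of open subsets $V_0\subset\dots\subset V_N=V$, together with a weighting $I^c$ of $V_c$ along $V_c\smallsetminus V_{c-1}$ for $1\le c\le N$.
\end{definition}

We blow up these weightings in descending order. Start with $V^{[N]}=V$. Suppose that we have $V^{[c]}\to V$, with an action of $\Gm^{N-c}$ and functions $s_{c+1},\dots,s_N$ of the standard weights, and that the locus where these functions are all invertible is $V_c\times\Gm^{N-c}$. The ideal $I^c_n$ defines a closed subscheme of this locus. Let $\bar I_n$ be the ideal of its schematic closure in $V^{[c]}$. If $\bigoplus_{n\geq 0}\bar I_n$ is locally finitely generated, then $\bar I$ is an invariant weighting, and we put $V^{[c-1]}=B(V^{[c]},\bar I)$, with new function $s_c$.

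\begin{definition}
The weighted stratification is \emph{admissible} if this finite generation holds at every step. In that case we write $p:\hV\to V$ for $V^{[0]}\to V$, and $\tau=s_1\cdots s_N$.
\end{definition}

\begin{lemma}\label{Lem:basechange}
\begin{enumerate}
\item If $V$ is admissible, then $[\hV/\bT]$ is a Deligne--Mumford stack, proper over $V$. The function $s_c$ is invertible over $V_{c-1}$, and $\{\tau\neq0\}=p^{-1}(V_0)=V_0\times\bT$.
\item Let $V'\to V$ be smooth, and give $V'$ the pulled back weighted stratification. If $V$ is admissible then so is $V'$, and $\widehat{V'}=V'\times_V\hV$. If $V'\to V$ is surjective and $V'$ is admissible, then $V$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The morphism $[\hV/\bT]\to V$ is a composite of weighted blowups, and the center of step $c$ lies over the closed set $V\smallsetminus V_{c-1}$. This gives (1). For (2), schematic closure and the formation of $B(U,I)$ commute with flat base change, and finite generation can be checked on a smooth cover.
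\end{proof}

By (2), an action of an algebraic group on $V$ that preserves the weighted stratification lifts to $\hV$. It fixes the $s_c$ and commutes with $\bT$.

\subsection{Slices}\label{Sec:slices}
Until Definition~\ref{Def:Y} we work over $\overline F$. By Kostant \cite{Kostant}, $\chi$ is flat, and it is smooth along the regular elements, whose complement has codimension at least two in each fiber. Hence $X$ is a normal complete intersection in $\fg\times\ft$, and $X_0$ is dense in it. The group $G\times\Gm$ acts on $X$ by
\[
(g,t)(Y,v)=(t^2\Ad(g)Y,\ t^2v).
\]

Suppose that $G$ is semisimple and let $O\subset\fg$ be a nilpotent orbit. Choose a triple $(e,h,e_-)$ with $e\in O$; for $O=0$ we take the zero triple. Let $\lambda:\Gm\to G$ be the cocharacter with derivative $h$, and let $S=e+\ker\ad e_-$. We use the following standard facts (\cite[\S7.4]{Slodowy}, \cite[Chapter~3]{CM}).
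\begin{enumerate}
\item[(S1)] The morphism $G\times S\to\fg$ is smooth, and $S\cap O$ is the reduced point~$e$.
\item[(S2)] The action $s\cdot y=s^2\Ad(\lambda(s)^{-1})y$ fixes $e$ and preserves $S$. The linear coordinates on $S$ have weights $n_j+2$, where the $n_j+1$ are the dimensions of the irreducible $\mathfrak{sl}_2$-summands of $\fg$.
\item[(S3)] If $g$ centralizes $e$, then $\lambda(s)g\lambda(s)^{-1}$ has a limit as $s\to0$.
\item[(S4)] All triples with $e\in O$ are conjugate.
\end{enumerate}

The \emph{cone} of $O$ is $C=S\times_\fc\ft\subset X$. The cocharacter $\nu(s)=(\lambda(s)^{-1},s)$ of $G\times\Gm$ preserves $C$ and contracts it to its \emph{vertex} $o=(e,0)$. By (S1) the morphism $G\times C\to X$ is smooth. So $C$ is normal, and being connected it is irreducible. It is a complete intersection in $S\times\ft$, finite over $S$. Let $J_n\subset\cO(C)$ be the ideal spanned by the functions of weight at least $n$.

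\begin{proposition}\label{Prop:invariance}
The open set $G\cdot C\subset X$ has a unique $G\times\Gm$-invariant weighting $I^O$ along $O\times0$ whose restriction to $C$ is $(J_n)$. It does not depend on the triple.
\end{proposition}

The proof is in Appendix~\ref{App:invariance}.

\subsection{The strata of the adjoint family}
Let $G$ be reductive again. For a Levi subgroup $M\supset T$, write $M'$ for the derived group, $\fm'$ for its Lie algebra, and $\ft_M=\ft\cap\fm'$. Then $X_M=\fz_M\times X_{M'}$. Let $\ft^M\subset\ft$ be the open set where no root outside $M$ vanishes. Recall that the centralizer $G_v$ of $v\in\ft$ is a Levi subgroup, and that its Weyl group is the stabilizer of $v$ in $W$ \cite{Steinberg}. Thus $v\in\ft^M$ if and only if $G_v\subset M$.

\begin{lemma}\label{Lem:Levi}
Over $\ft^M$, the action gives an isomorphism $G\times^MX_M\to X_G$.
\end{lemma}

\begin{proof}
The map $G\times^M\fm\to\fg$ is \'etale at $(g,Y)$ when $\ad Y$ is invertible on $\fg/\fm$. The map $\ft/W_M\to\ft/W$ is \'etale on the image of $\ft^M$. It follows by base change that the morphism in the statement is \'etale, so we need only check that it is bijective on points.

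If $(Y,v)\in X_G$, we may conjugate $Y$ so that its semisimple part is $v$. Then $Y$ lies in $\operatorname{Lie}G_v\subset\fm$, and $(Y,v)\in X_M$. Suppose next that $(Y_1,v)$ and $(Y_2,v)$ lie in $X_M$ and $\Ad(g)Y_1=Y_2$. After conjugating by $M$ we may assume that both semisimple parts are $v$. Then $g\in G_v\subset M$.
\end{proof}

In particular $X_0=G/T\times\ft^\reg$.

\begin{definition}\label{Def:strata}
Given $(Y,v)\in X$, conjugate $Y$ so that its Jordan decomposition is $v+n$. The \emph{type} of $(Y,v)$ is the pair $\sigma=(M,O)$, where $M=G_v$ and $O$ is the $M$-orbit of $n$. Its \emph{index} is $c(\sigma)=\dim\fm'-\dim O$. We write $X_\sigma$ for the set of points of type $\sigma$, and $X_c$ for the set of points of index at most $c$.
\end{definition}

The index is zero only for $M=T$, so the notation $X_0$ is consistent. We identify the types for $M$, and those for $M'$, with the types $(L,O')$ for $G$ that have $L\subset M$. Types are then preserved by Lemma~\ref{Lem:Levi} and by the projection $X_M\to X_{M'}$.

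For $\sigma=(M,O)$ with $M\neq T$, let $C\subset X_{M'}$ be the cone of $O$. Let $V_\sigma\subset G\times\fz_M\times C$ be the open set of points $(g,z,y,v)$ with $z+v\in\ft^M$, and define
\[
\psi_\sigma:V_\sigma\to X,\qquad (g,z,y,v)\mapsto(\Ad(g)(z+y),\ z+v).
\]

\begin{lemma}\label{Lem:chart}
The morphism $\psi_\sigma$ is smooth and its image $U_\sigma$ contains $X_\sigma$. The type of $\psi_\sigma(g,z,x)$ is the type of $x\in X_{M'}$. This is $\sigma$ if $x=o$, and has index less than $c(\sigma)$ otherwise.
\end{lemma}

\begin{proof}
All but the last assertion follow from Lemma~\ref{Lem:Levi} and the smoothness of $M'\times C\to X_{M'}$. Let $x=(y,v)\neq o$ have type $\sigma'=(L,O')$. The centralizer of $y$ in $\fm'$ has dimension $c(\sigma')+\dim(\fz_L\cap\fm')$. By (S1) this dimension is at most $\dim S=c(\sigma)$. If $v\neq0$, then $\fz_L\cap\fm'\neq0$ and we are done. If $v=0$, then $y\neq e$ is nilpotent. It lies outside $O$ by (S1), and its orbit has $e$ in its closure by (S2). So $\dim O'>\dim O$.
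\end{proof}

It follows that the sets $X_c$ are open, and that $X_c\smallsetminus X_{c-1}$ is the topological disjoint union of the strata of index $c$. Each stratum is irreducible.

Pull back the weighting $I^O$ of Proposition~\ref{Prop:invariance} along $X_M\to X_{M'}$. The result is $M$-invariant, so by Lemma~\ref{Lem:Levi} it is the restriction of a unique $G$-invariant weighting $I^\sigma$ of $U_\sigma$ along $X_\sigma$. The weightings $I^\sigma$ of index $c$ glue with the unit ideal on $X_{c-1}$ to a weighting of $X_c$. Taking $N=\dim\fg$, we obtain a weighted stratification of $X$. We use the same $N$ for all Levi subgroups and their derived groups.

\begin{proposition}\label{Prop:compatible}
The weighted stratification of $X$ is invariant under $G\times\Gm$ and $W$, and is defined over $F$. Its pullback by $\psi_\sigma$ is the pullback of the weighted stratification of $C$ obtained by restriction from $X_{M'}$. The latter is invariant under the contracting action, and its weighting at the vertex is $(J_n)$.
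\end{proposition}

\begin{proof}
Invariance under $G$ holds by construction, and invariance under $\Gm$ is inherited from $I^O$. No choices enter the construction, so it is preserved by automorphisms of the pair $(G,T)$, including the semilinear ones coming from the Galois group. Conjugation by the normalizer of $T$, combined with $G$-invariance, gives $W$-invariance.

Let $\sigma'=(L,O')$ with $L\subset M$. Over $\ft^M$ we have two weightings along the stratum of type $\sigma'$ in $X_M$: the restriction of the one on $X_G$, and the pullback of the one on $X_{M'}$. Both are $M$-invariant and both restrict on $X_L$ to the pullback of $I^{O'}$. They agree by Lemma~\ref{Lem:Levi} for $L\subset M$. With $G$-invariance this proves the assertion about $\psi_\sigma$. The last sentence follows from Proposition~\ref{Prop:invariance} and from the fact that $\nu$ takes values in $M'\times\Gm$.
\end{proof}

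We show in Proposition~\ref{Prop:local} that this weighted stratification is admissible.

\begin{definition}\label{Def:Y}
We put $\cY=[\hX/\bT]$.
\end{definition}

\section{The model is semistable}

\subsection{Cones}
Let $C=\Spec A$, where $A=\bigoplus_{n\ge0}A_n$ and $A_0$ is the ground field. Let $C^*$ be the complement of the vertex. Suppose that $C$ has a $\Gm$-invariant weighted stratification with $C_c=C$, $C_{c-1}=C^*$ and $I^c_n=A_{\ge n}$, and that $C^*$ is admissible. Step $c$ of the construction for $C^*$ has empty center, so
\[
\widehat{C^*}=\Gm\times Q,\qquad\text{where }Q:=\{s_c=1\}\subset\widehat{C^*}.
\]

\begin{lemma}\label{Lem:cone}
The scheme $C$ is admissible, and there is an isomorphism $\hC\simeq\bA^1\times Q$ under which
\[
s_c(s,x)=s,\qquad s_j(s,x)=s_j(x)\ \ (j\neq c),\qquad p(s,x)=s\cdot p(x).
\]
\end{lemma}

\begin{proof}
The steps $j>c$ only add factors $\Gm$, and we omit them. Sending $a\in A_n$ to $as^{-n}$ gives an isomorphism $A[s]\simeq\bigoplus_nA_{\ge n}s^{-n}$. Therefore $C^{[c-1]}=\bA^1\times C^*$, with structure map $(s,x)\mapsto s\cdot x$.

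Let $Q^{[j]}$ be the result of applying steps $c-1,\dots,j+1$ to $C^*$. Suppose that $C^{[j]}=\bA^1\times Q^{[j]}$, with structure map $(s,x)\mapsto s\cdot p(x)$. On the locus where $s_{j+1},\dots,s_c$ are invertible, the pullbacks of $I^j_n$ by $s\cdot p(x)$ and by $p(x)$ coincide, because $I^j_n$ is invariant. So the subscheme whose closure we must take is $\Gm\times Z_n$, where $Z_n$ is the corresponding subscheme for $Q^{[j]}$. Its closure is $\bA^1\times\overline{Z_n}$. Thus step $j$ for $C$ is the pullback of step $j$ for $Q^{[j]}$, and $C^{[j-1]}=\bA^1\times Q^{[j-1]}$.
\end{proof}

\subsection{The local form}
For the rest of this section we work over $\overline F$. Write $\wt_M$ for the wonderful model of $\ft_M$. Two properties are immediate from the description by blowups.
\begin{enumerate}
\item[(W1)] Over $\ft^M$, the variety $\wt$ and its boundary agree with $\fz_M\times\wt_M$ and its boundary.
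\item[(W2)] For $M\neq T$, the variety $\wt_M$ is the total space of a line bundle over a smooth modification $P_M$ of $\bP(\ft_M)$, compatibly with scalar multiplication. The zero section is $D_M$, and the other boundary divisors are pulled back from $P_M$.
\end{enumerate}

\begin{definition}
Let $Z$ be a scheme with functions $s_1,\dots,s_N$ and a morphism $\tilde u:Z\to\wt$. Let $x\in Z$ be a closed point and $J=\{j:s_j(x)=0\}$. Choose local coordinates $t_1,\dots,t_k,w_1,\dots,w_m$ at $\tilde u(x)$ in which the boundary is $t_1\cdots t_k=0$. We say that $\tilde u$ is \emph{standard} at $x$ if
\begin{enumerate}
\item $Z$ is smooth at $x$, and the differentials of the $s_j$ with $j\in J$ and of the $\tilde u^*w_l$ are linearly independent there;
\item there is a partition of $J$ into nonempty sets $J_1,\dots,J_k$ such that $\tilde u^*t_i$ is a unit times $\prod_{j\in J_i}s_j^2$.
\end{enumerate}
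\end{definition}

By (2) the differentials of the $\tilde u^*t_i$ vanish at $x$, so the definition does not depend on the coordinates. It is local on $Z$ in the smooth topology.

\begin{proposition}\label{Prop:local}
The weighted stratification of $X$ is admissible. The morphism $u\circ p$ lifts to $\tilde u:\hX\to\wt$, which is standard at every point.
\end{proposition}

\begin{proof}
We prove this over $X_c$ by induction on $c$, for all groups of dimension at most $N$ simultaneously. A standard lift is unique, since the locus $\tau\neq0$ is then dense and maps to $\ft^\reg$. So standard lifts descend along smooth covers, and the whole assertion is local in the smooth topology. For $c=0$ it holds because $X_0\to\ft^\reg$ is smooth.

Let $\sigma=(M,O)$ have index $c>0$ and cone $C$. By Proposition~\ref{Prop:compatible}, Lemma~\ref{Lem:basechange} and (W1), it suffices to prove the assertion for $C\to\ft_M$. By Lemma~\ref{Lem:chart}, the smooth morphism $M'\times C^*\to X_{M'}$ lands in the locus of index less than $c$. The inductive hypothesis shows that $C^*$ is admissible and gives a standard lift $\tilde u_Q:Q\to\wt_M$.

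By Lemma~\ref{Lem:cone}, $C$ is admissible and $\hC=\bA^1\times Q$. The contracting action has weight two on $\ft_M$. So by (W2) the required lift is
\begin{equation}\label{Eq:lift}
\tilde u(s,x)=s^2\,\tilde u_Q(x).
\end{equation}
Points with $s\neq0$ lie over $C^*$, so it remains to consider a point $(0,x)$. Let $t_1$ be a linear coordinate on the fibers of $\wt_M\to P_M$, and take the other coordinates from $P_M$. Those other coordinates have the same pullback by $\tilde u$ and by $\tilde u_Q$, while $\tilde u^*t_1=s^2\,\tilde u_Q^*t_1$. If $\tilde u_Q(x)$ lies on the zero section, we add $c$ to the set $J_1$ for $\tilde u_Q$. If it does not, then $\tilde u_Q^*t_1$ is a unit and we take $J_1=\{c\}$. In both cases the independence of the differentials follows from that on $Q$, because $s$ is the coordinate on the factor $\bA^1$.
\end{proof}

By uniqueness, $\tilde u$ is $\bT$-invariant, $G\times W$-equivariant, and defined over $F$. The proposition and the action of $\bT$ show that $(s_1,\dots,s_N):\hX\to\bA^N$ is smooth.

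\subsection{The boundary}
The divisor $s_c=0$ is smooth. Its open subset where no other $s_j$ vanishes is dense, and maps to $X_c\smallsetminus X_{c-1}$. For $\sigma$ of index $c$, let $E_\sigma\subset\hX$ be the closure of the part of this subset lying over $X_\sigma$. Then $\{s_c=0\}$ is the disjoint union of these $E_\sigma$. We use the same notation for their images in $\cY$.

\begin{lemma}\label{Lem:boundary}
Each $E_\sigma$ is irreducible, and $\tilde u^*D_M=2\sum_OE_{M,O}$. Distinct divisors $E_{\sigma_1},\dots,E_{\sigma_k}$ have a common point if and only if the $X_{\sigma_i}$ form a chain in the closure order.
\end{lemma}

\begin{proof}
Let $\sigma=(M,O)$. In the chart $\psi_\sigma$, the open part of $E_\sigma$ is covered by a nonempty open subset of $G\times\fz_M\times C_0\times\Gm^{N-1}$, which is irreducible. By \eqref{Eq:lift} it maps into $D_M$ and misses the other boundary divisors. The formula for $\tilde u^*D_M$ now follows from Proposition~\ref{Prop:local}.

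The strata of $C$ are stable under the contracting action. So a type $\sigma'\neq\sigma$ occurs in $C^*$ exactly when $X_\sigma\subset\overline{X_{\sigma'}}$, and the divisor $E_{\sigma'}$ of $\bA^1\times Q$ is pulled back from $Q$. Since this criterion involves only $C$, the closure order on the types for a Levi subgroup is induced from that for $G$.

Divisors of equal index are disjoint and strata of equal index are incomparable, so assume $c(\sigma_1)>\dots>c(\sigma_k)$. If $\bigcap E_{\sigma_i}$ is nonempty, it has a point on no other divisor. Such a point lies over $X_{\sigma_1}$, since a point over $X_\sigma$ lies on $E_\sigma$ and on no divisor of larger index. We claim that $\bigcap E_{\sigma_i}$ meets the fiber over a given point of $X_{\sigma_1}$ if and only if the strata form a chain. That fiber is $0\times Q$, formed from the cone $C$ of $\sigma_1$, so the claim is clear for $k=1$. For $k>1$, induction shows that $\bigcap_{i\geq2}E_{\sigma_i}$ meets $Q$ exactly when $\sigma_2$ occurs in $C^*$ and $\sigma_2,\dots,\sigma_k$ form a chain.
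\end{proof}

\subsection{Volume forms}
Let $dv$ be a constant volume form on $\ft$. The dualizing sheaf of the complete intersection $X$ is generated by the residue
\[
\Omega=dY\wedge dv\Big/\bigwedge_i d\bigl(\chi_i(Y)-\chi_i(v)\bigr),
\]
which is $\pm\,\omega\wedge dv$ on $X_0$. Each cone $C\subset S\times\ft_M$ has an analogous generator $\Omega_C$. On $X_0\times\bT$ and on $C_0\times\bT$ put
\[
\widehat\Omega=p^*\Omega\wedge\bigwedge_j\frac{ds_j}{s_j},
\qquad
\widehat\Omega_C=p^*\Omega_C\wedge\bigwedge_j\frac{ds_j}{s_j}.
\]
Write $r_M=\dim\ft_M$, so that $b(M,O)=c(M,O)-r_M$.

\begin{lemma}\label{Lem:form}
The divisors of $\widehat\Omega$ and $\widehat\Omega_C$ have the same pullback to $\hV_\sigma$, and
\[
\dv\widehat\Omega=\sum\bigl(b(M,O)+2r_M-1\bigr)\,E_{M,O}.
\]
\end{lemma}

\begin{proof}
Let $\eta$ be a local generator of the relative forms of top degree for $\psi_\sigma$. Both $\psi_\sigma^*\Omega\wedge\eta$ and $dg\wedge dz\wedge\Omega_C$ generate the dualizing sheaf of $V_\sigma$, so they differ by a unit. The form $\eta$ also generates the relative forms of top degree for the base change $\hV_\sigma\to\hX$. This gives the first assertion.

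Let $c=c(\sigma)$. By (S2), the weights of the coordinates on $S$ add up to $\dim\fm'+c$. The degrees of the basic invariants of $\fm'$ add up to $(\dim\fm'+r_M)/2$, and the weight of each is twice its degree. Hence $\Omega_C$ has weight
\[
a=(\dim\fm'+c)+2r_M-(\dim\fm'+r_M)=b(M,O)+2r_M .
\]
On the open subset $\bA^1\times C_0\times\Gm^{N-1}$ of $\hC$ we have $p(s,x)=s\cdot x$. There $\widehat\Omega_C$ is $s^{a-1}$ times a nowhere vanishing form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:semistable}]
The opening assertions and (1) follow from Lemma~\ref{Lem:basechange}, Proposition~\ref{Prop:local} and Lemma~\ref{Lem:boundary}. Being standard depends only on the divisors of the $s_j$ and is local in the smooth topology, so it holds on \'etale charts of $\cY$. After extracting square roots of the units we obtain the coordinates in (2).

The form $\bigwedge ds_j/s_j$ is the invariant volume form on the fibers of $\hX\to\cY$. So by Lemma~\ref{Lem:form}, $\Omega$ vanishes to order $b(M,O)+2r_M$ along $E_{M,O}$ as a logarithmic form on $\cY$. The form $dv$ vanishes to order $r_M$ along $D_M$ as a logarithmic form on $\wt$. Since $\tilde u^*D_M=2\sum E_{M,O}$, the quotient $\omega=\pm\,\Omega/dv$ has the divisor stated in (3).
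\end{proof}

\section{Igusa varieties}

From now on $\fg$ is semisimple and nonzero, of rank $r$. We write $E_O$ for $E_{G,O}$.

\subsection{Lines}
Let $\hX^\flat\subset\hX$ be the complement of the divisors $E_{M,O}$ with $M\neq G$. It is the preimage of the part of $\wt$ lying over $\bP(\ft^\reg)$. On $\hX^\flat$ we have $\tilde u^*D_G=\dv(\tau^2)$. Therefore
\[
u':=\tau^{-2}\,(u\circ p)
\]
is a morphism $\hX^\flat\to\ft^\reg$.

\begin{lemma}\label{Lem:smooth}
The morphism $(s_1,\dots,s_N,u'):\hX^\flat\to\bA^N\times\ft^\reg$ is smooth.
\end{lemma}

\begin{proof}
This is clear where $\tau\ne0$. Consider a point where the set $J$ of vanishing $s_j$ is nonempty. By Proposition~\ref{Prop:local}, the induced map to $\bA^J\times\bP(\ft^\reg)$ is a submersion there. The remaining directions come from $\bT$. A factor of $\bT$ indexed by $J$ rescales $u'$ and changes none of the $s_j$. A factor indexed by $j\notin J$ rescales $s_j$ and $u'$.
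\end{proof}

\begin{definition}
For $\gamma\in\ft^\reg(F)$ put $\hI_\gamma=u'^{-1}(\gamma)$. Let $K\subset\bT$ be the kernel of the product of the coordinates, and put $\cI_\gamma=[\hI_\gamma/K]$. We write $\pi$ for the composite of $p$ with $X\to\fg$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{Th:Igusa}, parts (1) and (2)]
Let $\ell\subset\wt$ be the strict transform of the line through $\gamma$. Then
\[
\cY\times_{\wt}\ell=[u'^{-1}(\Gm\gamma)/\bT]=[\hI_\gamma/K'],
\]
where $K'\subset\bT$ is the subgroup on which the product of the coordinates is $\pm1$. So $\cI_\gamma$ is an \'etale double cover of a closed substack of $\cY$. It follows that $(\pi,\tau^2)$ is proper, and hence so is $(\pi,\tau)$. Part (1) follows from $\{\tau\neq0\}=X_0\times\bT$. By Lemma~\ref{Lem:smooth}, $\hI_\gamma$ is smooth over $\bA^N$, which gives the smoothness of $\cI_\gamma$ and the description of its special fiber.

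Since $u\circ p=\tau^2u'$, the form $\widehat\omega=\omega\wedge\bigwedge ds_j/s_j$ on $\hI_\gamma$ is $\pm\,\tau^{-2r}\,\widehat\Omega/u'^*dv$. By Lemma~\ref{Lem:form},
\begin{equation}\label{Eq:order}
\dv\widehat\omega=\sum_O\bigl(b(G,O)-1\bigr)E_O .
\end{equation}
Up to sign, $\widehat\omega$ is the product of $\omega\wedge d\tau/\tau$ with the invariant form on $K$. This proves (2).
\end{proof}

\subsection{Compactified slices}\label{Sec:compactified}
Let $e\in O(F)$, choose the triple over $F$, and put $c=c(G,O)$ and $b=b(e)$. The cone $C$, its contracting action and the chart $G\times C\to X$ are defined over $F$. Restricting the equality $G\times\hC=(G\times C)\times_X\hX$ to the identity of $G$ shows that $\hC=\bA^1\times Q$ is the preimage of $C$ in $\hX$.

By \eqref{Eq:lift} and (W2), a point $(s,x)$ lies in $\hX^\flat$ if and only if $x$ does. By Lemma~\ref{Lem:cone} we then have $\tau(s,x)=s\,\tau(x)$ and $u'(s,x)=u'(x)$. Hence
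\[
\hI_\gamma\cap\hC=\bA^1\times\hS,\qquad\text{where }\hS:=\hI_\gamma\cap Q .
\]
We let $K$ act on $\hS$ through its identification with $0\times\hS$. On $\hS$ the symbol $\tau$ means $\prod_{j\neq c}s_j$.

\begin{proof}[Proof of Theorem~\ref{Th:Igusa}, part (3)]
The fiber of $E_O\to\fg$ over $e$ is $\oS=[\hS/K]$, which is proper by the properness of $(\pi,\tau)$. The morphism $G\times\bA^1\times\hS\to\hI_\gamma$ is smooth, so $(s_j)_{j\neq c}:\hS\to\bA^{N-1}$ is smooth by Lemma~\ref{Lem:smooth}. Thus $\oS$ is smooth and $\tau=0$ is a simple normal crossings divisor on it. Only the types occurring in $C^*$ contribute, and these have $O\subset\overline{O'}$ and $O'\neq O$.

Where $\tau(s,x)\neq0$, consider the point
\[
y:=\tau(s,x)^{-1}\cdot\pi(s,x)=\tau(x)^{-1}\cdot\pi(x)\ \in\ \Sigma,
\]
where the dot is the contracting action on $S$. The first expression is $K$-invariant and the second does not involve $s$. So $y$ is a $K$-invariant morphism on the locus $\tau\neq0$ of $\hS$. The corresponding locus of $Q$ is $C_0\times\Gm^{N-1}$. Therefore $y$ and the $s_j$ with $j\neq c$ identify the locus $\tau\neq0$ of $\hS$ with $\Sigma\times K$.

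Put $\theta=y^*\omega_e\wedge\bigwedge_{j\neq c}ds_j/s_j$. By the first assertion of Lemma~\ref{Lem:form}, formula \eqref{Eq:order} also holds on $\bA^1\times\hS$ for the form $\pi^*\omega_e\wedge\bigwedge_jds_j/s_j$. Here $\omega_e$ is regarded as a relative form on the regular semisimple part of $S$ over $\fc$. The computation in that lemma shows that $\omega_e$ has weight $b$. Since $\pi=(s\tau)\cdot y$, our form is $\pm(s\tau)^b\,\theta\wedge ds/s$. We conclude that
\begin{equation}\label{Eq:poles}
\dv\theta=\sum_{O'}\bigl(b(G,O')-b-1\bigr)\,E_{O'}|_{\hS},
\end{equation}
and $b(G,O')-b=\dim O-\dim O'$.
\end{proof}

\subsection{Curves in the Lie algebra and in the group}\label{Sec:curves}
Let $\Delta\to\ft$ be a smooth curve that passes through the origin at one point, with regular tangent direction, and lies otherwise in $\ft^\reg$. Its lift to $\wt$ is transverse to $D_G$ and misses the other boundary divisors. We can therefore choose the coordinates $w_l$ of Theorem~\ref{Th:semistable}(2) to cut out $\Delta$. So $\cY\times_{\wt}\Delta$ is smooth, its special fiber is $2\sum E_O$, and the order of $\omega$ is given by Theorem~\ref{Th:semistable}(3). For any other curve meeting $\ft^\reg$, the pullback is still logarithmically smooth over the curve.

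To pass to the group, choose a faithful representation $G\subset GL_n$ and a $G$-equivariant projection $\mathfrak{gl}_n\to\fg$. Projecting $g-1$ gives an equivariant morphism $G\to\fg$ that is \'etale at $1$ and sends $T$ to $\ft$. By Luna's fundamental lemma \cite{Luna}, over a neighborhood of the image of $1$ in $T/W$ it is the base change of an \'etale morphism to $\fc$. Thus, over a neighborhood of $1\in T$, we have $G\times_{T/W}T=X\times_\ft T$ with $T\to\ft$ \'etale. Pulling back $\cY$ gives Igusa varieties for the curves in $T$ through the identity with regular tangent direction.

\section{Comparison with Shalika's expansion}

In this section $F$ is a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of order $q$. The ring of integers has volume one. We keep the notation of Section~\ref{Sec:compactified}. Since $K$ is split, $\oS(F)=\hS(F)/K(F)$.

\subsection{Points over a local field}

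\begin{lemma}\label{Lem:compact}
The action of $K(F)$ on $\hS(F)$ is proper and cocompact.
\end{lemma}

\begin{proof}
The stack $\oS$ is separated, so $K\times\hS\to\hS\times\hS$ is a proper morphism. This gives properness.

Consider one weighted blowup $B(U,I)$ with $U$ affine. Choose generators $x_i=a_is^{-n_i}$, with $n_i>0$, for $\bigoplus_{n\ge0}I_ns^{-n}$. Together with $s$ they embed $B(U,I)$ as a closed subscheme of $U\times\bA^1\times(\bA^m\smallsetminus0)$. Every $F$-point can be rescaled so that $q^{-1}\le\max|x_i|^{1/n_i}\le1$. If the point lies over a given compact subset of $U(F)$, the equations $a_i=s^{n_i}x_i$ then bound $|s|$. So the preimage of a compact set is compact modulo $F^\times$. Applying this at each step shows that the fibers of $\hX(F)\to X(F)$ are compact modulo $\bT(F)$.

Let $Z$ be the set of $F$-points over $(e,0)$ with $\tilde u\in\ell$. It is closed and invariant, so $Z=\bT(F)Z_1$ with $Z_1\subset Z$ compact. On $Z_1$ the values of $u'$ lie in a compact subset of $F^\times\gamma$. If $t\in\bT(F)$ and $x\in Z_1$ satisfy $u'(tx)=\gamma$, the product of the coordinates of $t$ therefore lies in a fixed compact subset of $F^\times$. So $t$ lies in a fixed compact set modulo $K(F)$. Since $\hS(F)$ is the closed subset $u'=\gamma$ of $Z$, it is compact modulo $K(F)$.
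\end{proof}

\begin{lemma}\label{Lem:inv}
The function $\inv\circ\,p$, defined where $\tau\neq0$, extends to a locally constant function on $\hX^\flat(F)$.
\end{lemma}

\begin{proof}
The function $\inv$ is locally constant on $X_0(F)=(G/T)(F)\times\ft^\reg(F)$, and is invariant under $G(F)\times F^\times$. We show that $\inv\circ\,p$ is constant near a point $x\in\hX^\flat(F)$, wherever it is defined, by induction on the index of $p(x)$. Index zero is clear.

Otherwise $p(x)=(e_1,0)$ for a nilpotent $e_1\in\fg(F)$. Let $C_1$ be its cone, formed over $F$, and write $x=(0,x_1)\in\hC_1=\bA^1\times Q_1$. The smooth morphism $G\times\hC_1\to\hX$ is open on $F$-points. So every point near $x$ is the image of a point $(g,s,x')$ with $x'$ near $x_1$. If $\tau\neq0$ there, its image in $X$ is $g\,\nu(s)\,p(x')$, which has the same invariant as $p(x')$. The point $x_1$ lies in $\hX^\flat(F)$ over $C_1^*$, so the inductive hypothesis applies to it.
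\end{proof}

On $\hS(F)$ we have $\inv(y(x),\gamma)=\inv(p(x))$ wherever $\tau\neq0$. So $\inv(y,\gamma)$ extends to a locally constant function on $\hS(F)$, which is $K(F)$-invariant by density. This proves the first assertion of Theorem~\ref{Th:germ}. We write $\kappa$ also for the composite of this function with $\kappa$.

\subsection{Principal values}
We recall the definition from \cite{Langlands,LS-PV} in the case we need. Let $\phi\in C_c^\infty(\hS(F))$. By \eqref{Eq:poles}, the integral $\int\phi\,|\tau|^\zeta\,|\theta|$ converges for $\operatorname{Re}\zeta\gg0$. Cutting the support into small coordinate boxes expresses it as a linear combination of integral powers of $q^{-\zeta}$ times products of integrals
\[
\int_{|s|\le q^{-m}}|s|^{\zeta+\beta-1}\,ds=\frac{(1-q^{-1})\,q^{-m(\zeta+\beta)}}{1-q^{-(\zeta+\beta)}},
\]
with $\beta=\dim O-\dim O'\neq0$. It is thus a rational function of $q^{-\zeta}$ that is regular at $\zeta=0$. Its value there is the \emph{principal value} $\PV\int\phi\,|\theta|$. Multiplying $|\tau|$ by a positive locally constant function does not change this value.

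By Lemma~\ref{Lem:compact} there is $\rho\in C_c^\infty(\hS(F))$ with $\int_{K(F)}\rho(kx)\,dk=1$ for all $x$, where $dk=\prod_{j\neq c}|dt_j/t_j|$. Indeed, take the indicator function of a compact open set meeting every orbit, and divide it by its integral over $K(F)$.

\begin{definition}
We put $\PV\int_{\oS(F)}\kappa\,|\omega_e|:=\PV\int_{\hS(F)}\rho\,\kappa\,|\theta|$.
\end{definition}

The next lemma shows that this does not depend on $\rho$. Choose homogeneous linear coordinates on $S$ over $F$, centered at $e$, and let $\bB\subset S(F)$ be the set where they are all integral. For $y\in S(F)$ put $\hgt(y)=q^n$, where $n\geq0$ is least with $\varpi^n\cdot y\in\bB$.

\begin{lemma}\label{Lem:zeta}
The integral
\[
\mathcal Z(\zeta)=\int_{\Sigma(F)}\kappa\,\hgt^{-\zeta}\,|\omega_e|
\]
converges absolutely for $\operatorname{Re}\zeta\gg0$ and is a rational function of $q^{-\zeta}$. Its value at $\zeta=0$ is $\PV\int_{\oS(F)}\kappa\,|\omega_e|$.
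\end{lemma}

\begin{proof}
Since the locus $\tau\neq0$ of $\hS$ is $\Sigma\times K$, we have
\[
\mathcal Z(\zeta)=\int_{\hS(F)}\rho\,\kappa\,\hgt(y)^{-\zeta}\,|\theta| .
\]
For $x\in\hS(F)$ we have $p(x)\in C^*$, and so $\pi(x)\neq e$. Let $m(x)$ be the least integer with $\varpi^{m(x)}\cdot\pi(x)\in\bB$. This is a locally constant function of $x$. From $y=\tau^{-1}\cdot\pi(x)$ we get
\[
|\tau|\,\hgt(y)=\max\bigl(|\tau|,\,q^{m(x)}\bigr),
\]
which is positive and locally constant on all of $\hS(F)$. The lemma follows.
\end{proof}

\subsection{The germ formula}\label{Sec:germ-proof}
Choose a nonnegative $\alpha\in C_c^\infty(G(F))$ with $\int\alpha\,|dg|=1$. The map $a:G(F)\times S(F)\to\fg(F)$ is a submersion by (S1). So
\[
f(Y)=\int_{a^{-1}(Y)}\alpha(g)\,\mathbf 1_\bB(y)\,\left|\frac{dg\wedge dy}{dY}\right|
\]
defines a function $f\in C_c^\infty(\fg(F))$, supported in $\Ad G(F)\,\bB$.

\begin{lemma}\label{Lem:test}
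For every regular semisimple $\gamma'\in\fg(F)$ we have
\[
\Phi(\gamma',f)=\int_{\bB\cap\Ad G(F)\gamma'}|\omega_e| .
\]
Moreover $\mu_e(f)=1$. If $e'$ represents another nilpotent $G(F)$-orbit and $\mu_{e'}(f)\neq0$, then $b(e')<b(e)$.
\end{lemma}

\begin{proof}
Let $Z$ be a $G(F)$-orbit with an invariant volume form $\eta$. Then $dY/\eta$ is an invariant volume element on the normal bundle of $Z$. The slice is transverse to $Z$, so $dy/(dY/\eta)$ is a volume form on $Z\cap S(F)$. Since $a^{-1}(Z)=G(F)\times(Z\cap S(F))$, Fubini's theorem gives
\[
\int_Zf\,|\eta|=\int_{Z\cap\bB}\bigl|dy/(dY/\eta)\bigr| .
\]
For $\eta=\omega$, the form on the right is $\pm\,\omega_e$. For the orbit of $e$, the intersection is the point $e$, and it has mass one by the choice of $dy$. Any other nilpotent orbit meeting the support of $f$ meets $S\smallsetminus\{e\}$, so it has larger dimension by Lemma~\ref{Lem:chart}.
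\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:germ}]
For $n\ge0$ let $v_n$ be the integral of $\kappa\,|\omega_e|$ over the subset $\hgt\le q^n$ of $\Sigma(F)$. The action of $\varpi^n$ carries this subset onto $\bB\cap\Sigma_{e,\varpi^{2n}\gamma}(F)$. It multiplies volumes by $q^{-nb(e)}$, and it carries points conjugate to $\gamma'$ to points conjugate to $\varpi^{2n}\gamma'$. By Lemma~\ref{Lem:test},
\[
v_n=q^{nb(e)}\sum_{\gamma'}\kappa(\inv(\gamma',\gamma))\,\Phi(\varpi^{2n}\gamma',f).
\]
For large $n$, the expansion \eqref{Eq:Shalika} and the same lemma give
\[
v_n=\Gamma_e^\kappa(\gamma)+\sum_{b(e')<b(e)}q^{n(b(e)-b(e'))}\,\Gamma_{e'}^\kappa(\gamma)\,\mu_{e'}(f).
\]
On the other hand, summation by parts gives
\[
\mathcal Z(\zeta)=(1-q^{-\zeta})\sum_{n\ge0}q^{-n\zeta}\,v_n .
\]
The sequences $q^{nd}$ with $d>0$, and changes in finitely many $v_n$, contribute functions that vanish at $\zeta=0$. A constant sequence contributes its value. Hence $\mathcal Z(0)=\Gamma_e^\kappa(\gamma)$, and Lemma~\ref{Lem:zeta} completes the proof.
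\end{proof}

\begin{remark}\label{Rem:center}
For reductive $G$ the germs are unchanged by translation along the center of $\fg$. Theorem~\ref{Th:germ} and its proof apply without change to the action of $G(F)$ on $[\fg,\fg]$.
\end{remark}

\subsection{Examples}

\begin{example}
If $e$ is regular, then $\Sigma$ is a single point of the Kostant section. So $\Gamma_e(\gamma)$ is a nonzero constant or zero, according as that point is $G(F)$-conjugate to $\gamma$ or not; compare \cite{Shelstad}. If $\fg$ is absolutely simple and $e$ is subregular, then $\Sigma$ is a smoothing of a simple surface singularity \cite{Slodowy}. The germ is the principal value of a two-form on the proper orbifold surface $\oS$, with a triple pole along the curve at infinity.
\end{example}

\begin{example}
Let $\fg=\mathfrak{sl}_2$, with $\chi=x_1^2+x_2x_3$ and $dY=dx_1\wedge dx_2\wedge dx_3$. Let $q$ be odd, and take $e=0$, $\mu_0(f)=f(0)$ and $\kappa=1$. Suppose that $\chi(\gamma)$ is a unit, and let $\epsilon=1$ if it is a square and $\epsilon=-1$ otherwise. Counting points over the residue field shows that the integral points of $\Sigma$ have volume $1+\epsilon/q$, and that the shell $\max|x_i|=q^j$ has volume $q^j(1-q^{-2})$ for $j\geq1$. Hence
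\[
v_n=\frac{\epsilon-1}{q}+\Bigl(1+\frac1q\Bigr)q^{2n}.
\]
The stable germ is $0$ for the split torus and $-2/q$ for the unramified elliptic torus. The vanishing and the sign agree with \cite{Rogawski}.
\end{example}

\appendix

\section{Invariance of the slice filtration}\label{App:invariance}

We prove Proposition~\ref{Prop:invariance}, in the notation of Section~\ref{Sec:slices}. Put $H=G\times\Gm$. Since $H=G\cdot\nu(\Gm)$, the smooth morphism $H\times C\to X$ has image $U=G\cdot C$.

\subsection*{The groupoid of the slice}
Consider the affine scheme
\[
R=\{(h,x)\in H\times C:\ hx\in C\},
\]
with the morphisms $d_0(h,x)=x$ and $d_1(h,x)=hx$ to $C$. They are equivariant for the action
\[
s\cdot(h,x)=(\nu(s)h\nu(s)^{-1},\ \nu(s)x).
\]
The $H$-orbit of $o$ is $O\times0$, and by (S1) it meets $C$ in the reduced point $o$. So the scheme $d_0^{-1}(o)$ is the stabilizer $H_o=G_e\cdot\nu(\Gm)$, which is reduced. By (S3), $s\cdot h$ has a limit as $s\to\infty$ for every $h\in H_o$. Hence all weights of $\cO(H_o)$ are at most zero.

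\subsection*{The two filtrations agree}
Let $J_n'$ and $J''_n$ be the ideals of $\cO(R)$ generated by $d_0^*J_n$ and $d_1^*J_n$. Then $\cO(R)/J_1'=\cO(H_o)$, and $J'_i/J'_{i+1}$ is a quotient of
\[
(J_i/J_{i+1})\otimes\cO(H_o).
\]
This has weights at most $i$. It follows that all weights of $\cO(R)/J_n'$ are less than $n$. The ideal $J_n''$ is generated by functions of weight at least $n$, so $J_n''\subset J_n'$. The involution $(h,x)\mapsto(h^{-1},hx)$ exchanges $d_0$ and $d_1$, and gives the opposite inclusion.

\subsection*{Descent}
We have $(H\times C)\times_U(H\times C)\simeq H\times R$. The two pullbacks of the ideal $\cO_H\otimes J_n$ to this scheme are generated by $J_n'$ and $J_n''$, so they coincide. By faithfully flat descent, $\cO_H\otimes J_n$ is the pullback of a unique ideal $I_n^O\subset\cO_U$. This ideal is $H$-invariant and restricts to $J_n$ on $C$. Conversely, any invariant ideal with that restriction pulls back to $\cO_H\otimes J_n$, which gives uniqueness. The axioms of a weighting can be checked on $H\times C$, where they are clear. Finally, any two triples are conjugate by (S4), so invariance shows that $I^O$ does not depend on the triple. \qed

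\end{document}
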